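\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A short construction of vertex-critical graphs without small critical edge sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_k(n)$ be the largest $r$ for which some $k$-vertex-critical graph on $n$ vertices stays $k$-chromatic whenever at most $r$ edges are deleted. Strengthening a conjecture of Dirac, Erd\H{o}s asked whether $f_k(n)\to\infty$ for each $k\ge 4$. Skottova and Steiner proved that $f_k(n)=\Omega(n^{1/3})$ for $k\ge 5$ by a long analysis of colorings of circulant graphs. We give a short, self-contained proof of their theorem, which treats all $k\ge 5$ at once and yields the stronger bound
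$$f_k(n)=\Omega(n^{1/2}).$$
The proof starts from a graph with \emph{many} critical edges and turns these edges into the vertices of a new graph. The same operation also gives $f_4(n)=\Omega(n^{1/4})$.
\end{abstract}

\maketitle

\section{Introduction}

A vertex, an edge or a set of edges of a graph is \emph{critical} if deleting it lowers the chromatic number. A $k$-chromatic graph all of whose vertices are critical is \emph{$k$-vertex-critical}. Such graphs are the minimal obstructions to $(k-1)$-colorability among induced subgraphs, and one may ask how far they can be from minimal with respect to edges. Following~\cite{ss}, a \emph{$(k,r)$-graph} is a $k$-vertex-critical graph with no critical set of at most $r$ edges.

Dirac conjectured in 1970 that $(k,1)$-graphs exist for all $k\ge 4$ (see~\cite{erdos}). Examples were found by Brown~\cite{brown} for $k=5$, by Lattanzio~\cite{lattanzio} for composite $k-1$, and by Jensen~\cite{jensen} for all $k\ge 5$. In 1985, Erd\H{o}s asked for more.

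\begin{problem}[Erd\H{o}s~\cite{erdos}]\label{prob}
For $k\ge 4$, let $f_k(n)$ be the maximum of all $r\ge 1$ admitting a $(k,r)$-graph of order $n$, or $0$ if there is no such $r$. Does $f_k(n)$ tend to infinity with $n$?
\end{problem}

Martinsson and Steiner~\cite{ms} constructed $(k,r)$-graphs when $k$ is large in terms of $r$. Skottova and Steiner then answered Problem~\ref{prob} for all $k\ge 5$ with the following result.

\begin{theorem}[Skottova and Steiner, Theorem~1.2 in~\cite{ss}]\label{thm:ss}
If $k\ge 5$ is fixed, then $f_k(n)=\Omega(n^{1/3})$.
\end{theorem}

Their proof shows that nearly proper colorings of a denser version of Jensen's circulant graphs are periodic. It distinguishes odd and even $k$ and needs special arguments for $k\in\{5,6,8\}$. A gluing construction then supplies the missing orders $n$. We know of no other proof.

\medskip
\paragraph*{\textbf{Our results.}}
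We give a short proof of the following statement, which contains Theorem~\ref{thm:ss}.

\begin{theorem}\label{thm:main}
For all integers $k\ge 5$, $r\ge 1$ and $n\ge 16(k-1)^2(r+2)^2$ there is a $(k,r)$-graph of order $n$. Hence, for all $k\ge 5$ and all $n$,
$$f_k(n)\ge \left\lfloor\frac{\sqrt n}{4(k-1)}\right\rfloor-2.$$
\end{theorem}

In~\cite{ss}, all orders are obtained above a threshold $\Theta(k^3r^3)$, and the exponent $1/2$ is obtained along a subsequence. Our method also applies to $k=4$.

\begin{theorem}\label{thm:four}
We have $f_4(n)=\Omega(n^{1/4})$.
\end{theorem}

In particular, Dirac's conjecture holds for $k=4$. This case was left open in~\cite{ss} and was still listed as open in June 2026~\cite{ferudun}; we cannot exclude that it has since been settled independently.

The proofs use none of the cited results, but several ideas have precedents. The graph in Lemma~\ref{lem:blowup} extends the arc graph of a digraph, whose colorings were studied by Harner and Entringer~\cite{he}. Arguing from vertices that meet no deleted edge is an idea of~\cite{ss}. Fixing the desired colorings first and then adding edges compatible with them is in the spirit of~\cite{ms,ss}. Finally, Section~\ref{sec:frame} uses two chains, each forced to have an exceptional position, and one edge to forbid each pair of positions. This is the mechanism behind the dense critical graphs of Dirac~\cite{dirac} and Toft~\cite{toft70}.

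\medskip
\paragraph*{\textbf{Notation.}}
Graphs are finite and simple. We write $[a,b]$ for $\{a,\dots,b\}$ and $\Z_q$ for the integers modulo $q$. Throughout, $q=k-1$ is the number of colors. An oriented edge points from its \emph{tail} to its \emph{head}. Orientations play no role in colorings.

\medskip
\paragraph*{\textbf{Organization.}}
Section~\ref{sec:blowup} reduces Theorem~\ref{thm:main} to the existence of a graph with many critical edges at almost every vertex, and Section~\ref{sec:frame} constructs that graph. These two sections are the entire proof of Theorems~\ref{thm:ss} and~\ref{thm:main}. Section~\ref{sec:four} is a supplement that proves Theorem~\ref{thm:four}, and Section~\ref{sec:conc} notes a limit of the method.

\section{Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:frame}}\label{sec:blowup}

Replacing each vertex of a graph by many twins protects its chromatic number against edge deletions, but twins are never critical. We repair this by making each copy of a vertex solely responsible for one critical edge. The following definition lists what is needed.

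\begin{definition}\label{def:frame}
A \emph{$(q,d)$-frame} $(H,S,F)$ consists of a graph $H$ that is not $q$-colorable, an independent set $S$ of $H$, and a set $F$ of edges of $H-S$, each with an orientation, such that:
\begin{enumerate}
\item[(i)] $H-e$ is $q$-colorable for every $e\in F$;
\item[(ii)] every vertex outside $S$ lies in a $q$-clique of $(H-S)-F$;
\item[(iii)] every vertex outside $S$ is the tail of at least $d$ edges of $F$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:blowup}
Let $q\ge 3$ and $r\ge 1$, and let $(H,S,F)$ be a $(q,r+1)$-frame. Then there is a $(q+1,r)$-graph of every order $n$ with $(r+1)|V(H)|\le n\le |F|$.
\end{lemma}

\begin{proof}
As long as $H-s$ is not $q$-colorable for some $s\in S$, delete $s$ from $H$ and $S$. This preserves the hypotheses, so we may assume that $H-s$ is $q$-colorable for all $s\in S$. Next, since $(r+1)|V(H)\setminus S|\le n-|S|\le |F|$, we may replace $F$ by a subset of size $n-|S|$ that still satisfies (iii). The discarded edges stay in $H$, and (i) and (ii) remain true.

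We define a graph $G$ on the $n$-element set $F\cup S$. For $x\in V(H)\setminus S$ let $C_x$ be the set of edges of $F$ with tail $x$, and for $s\in S$ let $C_s=\{s\}$. These sets partition $V(G)$. The edges of $G$ are as follows:
\begin{itemize}
\item for each $xy\in E(H)\setminus F$, join all of $C_x$ to all of $C_y$;
\item for each $e\in F$ with tail $x$ and head $y$, join the single vertex $e\in C_x$ to all of $C_y$.
\end{itemize}

Let $v\in F\cup S$. Take a proper $q$-coloring of $H-v$, and give all vertices of $C_x\setminus\{v\}$ the color of $x$. This is a proper coloring of $G-v$, because if $v$ is an edge $xy\in F$, then every edge of $G$ between $C_x$ and $C_y$ is incident with $v$. So $G-v$ is $q$-colorable for every vertex $v$, and $\chi(G)\le q+1$.

It remains to show that $G-R$ is not $q$-colorable when $R\subseteq E(G)$ and $|R|\le r$. Suppose it has a proper $q$-coloring. For $x\notin S$, the set $C_x$ is independent and has more than $r$ elements, so it contains a vertex $\hat x$ that meets no edge of $R$. Let $K$ be a clique containing $x$ as in (ii). In $G-R$, the $q-1$ vertices $\hat y$ with $y\in K\setminus\{x\}$ are adjacent to each other and to all of $C_x$. Hence $C_x$ is monochromatic, as it trivially is for $x\in S$.

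Give each $x\in V(H)$ the color of $C_x$. Any edge of $H$ can be written as $xy$ with $y\notin S$, where $y$ is the head if the edge is in $F$. Then $\hat y$ has a neighbor in $C_x$ in $G$, hence also in $G-R$, so $x$ and $y$ have different colors. We have properly $q$-colored $H$, a contradiction.
\end{proof}

The next lemma is proved in Section~\ref{sec:frame}.

\begin{lemma}\label{lem:frame}
For all $q\ge 4$ and $m\ge 4q$ there is a $(q,\lfloor m/(4q)\rfloor)$-frame $(H,S,F)$ with $|V(H)|=q(4m+1)$ and $|F|=m^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:frame}]
Put $q=k-1$ and $m=\lceil\sqrt n\,\rceil\ge 4q(r+2)$. Lemma~\ref{lem:frame} gives a $(q,r+1)$-frame with
$$(r+1)|V(H)|=q(r+1)(4m+1)\le\left(\frac m4-q\right)(4m+1)\le (m-1)^2<n\le m^2=|F|.$$
Now apply Lemma~\ref{lem:blowup}.
\end{proof}

\section{Proof of Lemma~\ref{lem:frame}}\label{sec:frame}

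\paragraph*{\textbf{Overview of the proof.}}
We write down $m^2$ colorings $\varphi_{ij}$ and form a graph $H_0$ from pairs of vertices that all of them distinguish. Every proper $q$-coloring of $H_0$ will turn out to agree with some $\varphi_{ij}$ on four cliques. This gives $4q$ choices for an oriented edge that excludes the pair $(i,j)$, and using the choices in turn gives (iii).

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
The vertex set consists of $S=\{s(a): a\in\Z_q\}$ and of $4m$ \emph{blocks} $x_t,y_t,x'_t,y'_t$, where $t\in[1,m]$. The block $x_t$ has $q$ vertices $x_t(a)$, $a\in\Z_q$, and likewise for the other blocks.

For $i,j\in[1,m]$ we define a \emph{standard coloring} $\varphi_{ij}$ with colors in $\Z_q$. It gives $s(a)$ the color $a$ and colors the unprimed blocks by the table
$$\begin{array}{c|ccc}
 & t<i & t=i & t>i\\ \hline
x_t(a) & a-1 & a & a+1\\
y_t(a) & a+2 & a & a+2
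\end{array}$$
It colors $x'_t(a)$ and $y'_t(a)$ by the same table with $j$ in place of $i$. Let $H_0$ be the graph in which two vertices are adjacent if they are not both in $S$ and receive different colors in every standard coloring. Each block is a $q$-clique of $H_0$.

\begin{claim}\label{claim}
Let $c$ be a proper $q$-coloring of $H_0$. After renaming the colors, there are $i,j\in[1,m]$ such that
$$c(x_i(a))=c(y_i(a))=c(x'_j(a))=c(y'_j(a))=a\qquad\text{for all }a\in\Z_q.$$
\end{claim}

\begin{proof}
Every color appears exactly once in every block. The vertex $s(a)$ is adjacent to all of $x_1$ except $x_1(a)$ and $x_1(a+1)$, so it shares its color with one of these two. Likewise, it shares its color with $y_1(a)$ or $y_1(a-2)$. Thus $c(s(a))=c(s(b))$ with $a\ne b$ would imply both $a-b=\pm1$ and $a-b=\pm2$, which is impossible in $\Z_q$ for $q\ge 4$. We may therefore name the colors so that $c(s(a))=a$ for all $a$. The edges to $S$ now force each vertex of a block to take one of the colors that it has in the standard colorings.

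Write $x_0(a)$ for $s(a-1)$, which is consistent with the table. The statement ``$c(x_t(a))=a-1$ for all $a$'' is true for $t=0$. It is false for $t=m$, since $c(x_m(a))\in\{a,a+1\}$. Let $i$ be the least $t$ for which it is false. In each standard coloring, $x_i(a)$ has the color of $x_{i-1}(a)$ or of $x_{i-1}(a+1)$, so it is adjacent to all the other vertices $x_{i-1}(b)$. Hence $c(x_i(a))\in\{a-1,a\}$ for all $a$, and by the choice of $i$ we have $c(x_i(a))=a$ for some $a$. As $x_i$ is a clique, this forces $c(x_i(a+1))=a+1$. Continuing around $\Z_q$ gives $c(x_i(a))=a$ for all $a$.

In a standard coloring, the vertices $y_i(a)$ and $x_i(a+2)$ have colors $(a,a+2)$, $(a+2,a+1)$ or $(a+2,a+3)$, so they are adjacent. Since $c(y_i(a))\in\{a,a+2\}$ and $c(x_i(a+2))=a+2$, we get $c(y_i(a))=a$. The same argument in the primed blocks, with the same names for the colors, gives $j$.
\end{proof}

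For $i,j\in[1,m]$ consider the $2q$ pairs
\begin{equation}\label{eq:pairs}
x_i(a)\,y'_j(a)\qquad\text{and}\qquad y_i(a)\,x'_j(a)\qquad(a\in\Z_q).
\end{equation}
Since $a-1,a,a+1,a+2$ are distinct, such a pair is monochromatic in a standard coloring exactly when both its vertices have color $a$. This happens in $\varphi_{ij}$ and in no other standard coloring.

An oriented pair from~\eqref{eq:pairs} has one of $4q$ \emph{types}, given by its form, the value of $a$ and the direction. Number the types by $\Z_{4q}$, independently of $i$ and $j$, and let $e_{ij}$ be the oriented pair from~\eqref{eq:pairs} of type $i+j \bmod 4q$. Let $F$ be the set of these $m^2$ distinct non-edges of $H_0$, and let $H$ be obtained by adding them to $H_0$.

By Claim~\ref{claim}, each proper $q$-coloring of $H_0$ makes some $e_{ij}$ monochromatic, so $H$ is not $q$-colorable. The set $S$ is independent. The coloring $\varphi_{ij}$ is proper on $H-e_{ij}$, which gives (i), and the blocks give (ii). Finally, when one of $i,j$ is fixed and the other runs through $[1,m]$, each type occurs at least $\lfloor m/(4q)\rfloor$ times among the $e_{ij}$. This gives (iii).
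\end{proof}

\section{Proof of Theorem~\ref{thm:four}}\label{sec:four}

With three colors, the cliques required in Definition~\ref{def:frame} can be added afterwards.

\begin{lemma}\label{lem:triangles}
Let $B$ be a graph that is not $3$-colorable, and let $D$ be a set of its edges, each with an orientation. Suppose that $B-e$ is $3$-colorable for all $e\in D$, that $B-D$ is connected, and that each vertex is the tail of at least $3d$ edges of $D$. Then there is a $(3,d)$-frame $(H,\emptyset,F)$ with $|V(H)|=3|V(B)|$ and $|F|=|D|$.
\end{lemma}

\begin{proof}
Let $V(H)=V(B)\times\Z_3$ and make each $\{v\}\times\Z_3$ a triangle. For $uv\in E(B)\setminus D$ add all three edges $(u,a)(v,a)$. For $uv\in D$ add just one of them, oriented like $uv$, and put it in $F$. At each tail $u$, use each value of $a$ at least $d$ times. Then (ii) and (iii) hold. If $\psi$ is a proper coloring of $B-e$ by $\Z_3$, where $e\in D$, then $(v,a)\mapsto\psi(v)+a$ properly colors $H$ minus the copy of $e$. So (i) holds.

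Suppose that $H$ has a proper coloring by $\Z_3$, and name the colors so that one triangle $\{v\}\times\Z_3$ is colored $a\mapsto a$. The only permutations of $\Z_3$ without fixed points are the two nonzero translations. Hence, if $uv\in E(B)\setminus D$ and the triangle at $u$ is colored by a translation, so is the triangle at $v$. As $B-D$ is connected, the coloring has the form $(v,a)\mapsto\psi(v)+a$. Every edge of $B$ has a copy in $H$, so $\psi$ is a proper $3$-coloring of $B$, a contradiction.
\end{proof}

We apply this to a variant of the $4$-critical graphs of large minimum degree due to Simonovits~\cite{simonovits} and Toft~\cite{toft72}.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $n$ be large, and let $\ell$ be the least positive even integer with $\ell^4\ge n$. Below, $i,j,t\in[0,\ell^2]$ and $u\in\Z_\ell$, and the second index of a vertex is read modulo $\ell$. To build $B$, take an edge $zz'$ and two odd cycles $x_0x_1\cdots x_{\ell^2}$ and $x'_0x'_1\cdots x'_{\ell^2}$, all disjoint. Add vertices $y_{i,u}$ adjacent to $x_i$ and $z$, and vertices $y'_{j,u}$ adjacent to $x'_j$ and $z'$. Finally, add a \emph{cross edge} $y_{i,j}y'_{j,i}$ for each pair $(i,j)$. Exchanging primed and unprimed vertices is an automorphism of $B$.

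Suppose that $B$ has a proper coloring by $\{1,2,3\}$, say with $z$ colored $2$ and $z'$ colored $1$. The cycles are odd, so some $x_i$ has color $1$ and some $x'_j$ has color $2$. Then both ends of $y_{i,j}y'_{j,i}$ have color $3$. Thus $B$ is not $3$-colorable.

We next find $3$-colorings with exactly one monochromatic edge.
\begin{itemize}
\item \emph{The edge $y_{i,j}y'_{j,i}$.} Color $z$ with $2$, $x_i$ with $1$, and the rest of the first cycle alternately with $2$ and $3$. Color $y_{t,u}$ with $3$ if $t=i$ and with $1$ otherwise. Do the same on the primed side, with $j$ in place of $i$ and the colors $1$ and $2$ exchanged.
\item \emph{The edge $x_iy_{i,j}$.} In the first coloring, recolor $y_{i,j}$ with $1$.
\item \emph{The edge $zy_{i,0}$.} Take the first coloring with $j=0$, chosen so that $x'_t$ has color $3$ exactly for odd $t$. Recolor $y_{i,0}$ with $2$, and recolor its neighbors $y'_{t,i}$, where $\ell\mid t$, with $3$. No neighbor of such a $y'_{t,i}$ now has color $3$: its neighbors are $z'$, the vertex $x'_t$ with $t$ even, and vertices of the form $y_{i',0}$.
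\end{itemize}

Let $D$ consist of the cross edges, the edges $x_iy_{i,u}$ and $x'_iy'_{i,u}$ with $u\notin\{0,1\}$, and the edges $zy_{i,0}$ and $z'y'_{i,0}$. By the above, $B-e$ is $3$-colorable for each $e\in D$. In $B-D$, the vertex $z$ is adjacent to all $y_{i,u}$ with $u\neq 0$, and $x_i$ is adjacent to $y_{i,0}$ and $y_{i,1}$. The same holds on the primed side and $zz'\notin D$, so $B-D$ is connected.

Each $y_{i,u}$ and each $y'_{j,u}$ lies in at least $\ell$ cross edges. Every graph has an orientation in which the in- and out-degree of each vertex differ by at most one (join a new vertex to all vertices of odd degree and follow Euler tours). Orient the cross edges in this way, and orient the other edges of $D$ away from $x_i$, $x'_i$, $z$ and $z'$. Then every vertex is the tail of at least $\ell/2$ edges of $D$.

Put $r=\lfloor\ell/7\rfloor$. We have $|V(B)|=(2+o(1))\ell^3$ and $n=(1-o(1))\ell^4$. So for large $n$,
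$$3(r+1)\le \ell/2\qquad\text{and}\qquad 3(r+1)|V(B)|\le n\le\ell^4\le |D|.$$
Lemma~\ref{lem:triangles} with $d=r+1$ and Lemma~\ref{lem:blowup} give a $(4,r)$-graph of order $n$. Hence $f_4(n)\ge\lfloor n^{1/4}/7\rfloor$ for large $n$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

Theorems~\ref{thm:main} and~\ref{thm:four} answer Problem~\ref{prob} affirmatively for every $k\ge 4$, but they do not determine the growth of $f_k$. Skottova and Steiner~\cite{ss} proved, by a separate argument that we have not revisited, that $f_k(n)=O(n/(\log n)^c)$ for an absolute constant $c>0$. Lemma~\ref{lem:blowup} cannot give an exponent above $1/2$, since a $(q,r+1)$-frame has more than $r+1$ vertices and so only yields orders $n>(r+1)^2$.

\begin{problem}
Is $f_4(n)=\Omega(n^{1/2})$? Does $f_5(n)/n^{1/2}$ tend to infinity?
\end{problem}

\end{document}
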